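\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1:}}

\begin{document}

\title{Entanglement Entropy of Gapless Interacting Fermions -- The Calabrese--Cardy Formula for Majorana Chains and an Area Law for the Honeycomb Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical Majorana chain, perturbed by any weak finite-range interaction that is invariant under translations and reflections, has ground state entanglement entropy $\frac16\ln L+\mathrm{const}+o(1)$ on intervals of length $L$. This is the Calabrese--Cardy formula with central charge $1/2$, for models with \emph{no} known exact solution. The same proof yields an area law for the half-filled Hubbard model on the honeycomb lattice at weak coupling. Neither system has a spectral gap. We write imaginary-time correlations as Gaussian Berezin integrals, starting from a Pfaffian bound given by H\"older's inequality for Schatten norms. A multiscale expansion then shows that the interaction, corrected by a multiple of the energy density, creates few low-energy excitations. A bound on entanglement Hamiltonians converts this into a bound on the entropy. Replicas are not needed.\bigskip

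\noindent\textbf{Keywords:} entanglement entropy, area law, interacting fermions, Berezin integral, Pfaffian bound.\bigskip

\noindent\textbf{AMS Subject Classification:} 82B10, 82B28, 81P42
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the entanglement of ground states of lattice fermions that interact and are \emph{gapless}. We first recall what is expected and what has been proven.

In 1994, Holzhey, Larsen and Wilczek \cite{HLW} computed the entropy of an interval in a conformal field theory of central charge $c$. Since the works of Vidal, Latorre, Rico and Kitaev \cite{VLRK} and of Calabrese and Cardy \cite{CC}, it is expected that critical quantum chains, solvable or not, satisfy
\begin{equation}\label{cc}
S(L)=\frac c3\ln L+\mathrm{const}+o(1)\ .
\end{equation}
In dimension $d\ge2$, a system whose gap closes only at isolated momenta should instead obey an area law. See the review \cite{ECP}.

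In 2004, Jin and Korepin \cite{JK} derived (\ref{cc}) for the XX chain, and Keating and Mezzadri \cite{KM} treated other quadratic chains. Ten years later, Leschke, Sobolev and Spitzer \cite{LSS} proved the corresponding leading asymptotics for the free Fermi gas in every dimension. These works reduce the entropy to a one-particle problem, which requires a quasi-free state.

In 2007, Hastings \cite{H} proved the area law for interacting chains with a gap. In 2013, Van Acoleyen, Mari\"en and Verstraete \cite{VMV} showed that area laws persist along gapped paths of Hamiltonians. They combined quasi-adiabatic continuation \cite{HW} with a bound on entangling rates in terms of \emph{operator norms}. The recent two-dimensional result \cite{OAI} on tensor network approximations also assumes a gap. Without a gap, there are conditional upper bounds with logarithmic losses \cite{Ma,BC}, and computations for special chains whose ground states are explicit \cite{Motzkin}. The effect of irrelevant perturbations has been analyzed non-rigorously, in \cite{CC10} for instance.

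Constructive methods, on the other hand, do reach gapless systems. Giuliani and Mastropietro constructed the ground state of the honeycomb Hubbard model in 2010 \cite{GM10}. In 2013 they identified $c=1/2$ in the finite-size free energy of non-solvable classical Ising models \cite{GM13}. Such results concern free energies and correlation functions, whereas the entropy is a nonlinear function of all correlations in a large region. We know of no earlier proof of (\ref{cc}) for a non-solvable chain, nor of an area law for a gapless Hubbard model.

We prove both. Let $S_\lambda$ be the ground state entropy at a small coupling constant $\lambda$. For the interacting Majorana chains of Definition \ref{models}, which include the self-dual Ising chain with next-nearest-neighbor couplings, we obtain
\[
S_\lambda(L)=\tfrac16\ln L+s(\lambda)+o(1)\ .
\]
For the half-filled honeycomb Hubbard model we obtain $S_\lambda(A)\le DL$ for all boxes $A$ of side at most $L$, uniformly in the volume.

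Our starting point is the method of Aza, Bru, de Siqueira Pedra and M\"ussnich \cite{ABPM}, which builds on \cite{PS,BP} and was designed for large deviations. They represent traces over self-dual CAR algebras by Gaussian Berezin integrals, and bound the resulting Pfaffians by H\"older's inequality for Schatten norms. This requires neither gauge invariance nor a frequency cutoff. Both points matter here: the chains do not conserve the particle number, and we must return from Berezin integrals to the spectral theory of the actual Hamiltonian. The argument has three parts:

\begin{itemize}
\item[(i)] We combine the Pfaffian bound with an infrared multiscale analysis of the kind used in \cite{GM10,GMR}. We show that the interaction density becomes irrelevant once a multiple of the energy density is subtracted. This subtraction does not affect the motion of the ground state $\Psi$ as $\lambda$ varies.

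\item[(ii)] We apply H\"older's inequality to $\Psi$ itself, regarded as a matrix. This bounds the entangling rate of a local generator $G$ in terms of $\|G\Psi\|$, rather than $\|G\|$, and of the entropy of a small region.

\item[(iii)] We perform quasi-adiabatic continuation one energy scale at a time, an idea related to the heuristic construction in \cite{SMX}. The generators may have large operator norms, but by (i) they are small on $\Psi$. Then (ii) yields a closed inequality for the entropies of boxes.
\end{itemize}

The main results are Theorems \ref{area} and \ref{main}. They rest on Theorem \ref{spectral}. Remark \ref{scope} lists what they do not cover. The sections are arranged as follows:

\begin{itemize}
\item Section \ref{s2} defines the models and treats the quasi-free case.
\item Section \ref{s3} gives the Berezin representation and the tree bounds.
\item Section \ref{s4} contains the multiscale analysis.
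\item Section \ref{s5} proves two inequalities on entanglement Hamiltonians.
\item Section \ref{s6} proves the main results.
\item Section \ref{s7} rewrites the models in terms of spins and electrons.
\end{itemize}

\begin{notation}\mbox{}\newline
The letter $D$ stands for finite positive constants that may change from line to line. They may depend on the model, but never on the volume, the temperature, $\lambda$, the region or the scale. Schatten norms are written $\|\cdot\|_{\mathcal S_p}$, and $\langle F;F'\rangle\doteq\langle FF'\rangle-\langle F\rangle\langle F'\rangle$.
\end{notation}

\section{Majorana Fermions on Lattices}\label{s2}

\subsection{The Models}

Let $\Gamma\subset\mathbb R^d$ be a Bravais lattice with reciprocal lattice $\Gamma^*$. Let $\Lambda$ be a $\Gamma$-periodic set of sites, possibly with a flavor index, which is usually included in the symbol $x\in\Lambda$. We work on the torus $\mathbb R^d/N\Gamma$ with $N$ large. The self-dual CAR algebra is generated by self-adjoint elements $\gamma_x$ with $\gamma_x\gamma_y+\gamma_y\gamma_x=2\delta_{xy}$, and is taken in its irreducible representation. The Hamiltonian is
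\[
H_\lambda\doteq H_0+\lambda V\ ,\qquad H_0\doteq\frac14\sum_{x,y}h_{xy}\gamma_x\gamma_y\ .
\]

\begin{definition}[Majorana chains and the honeycomb Hubbard model]\label{models}\mbox{}\newline
\emph{(M)} Here $\Lambda=\Gamma=\mathbb Z$, $N$ is even and $\gamma_{x+N}=-\gamma_x$. The non-zero entries of $h$ are $h_{x,x\pm1}=\mp i$. The interaction $V=\sum_uV(u)$ is the sum of the translates of a fixed even self-adjoint polynomial $V(0)$, invariant under the reflection $\gamma_x\mapsto(-1)^x\gamma_{-x}$. The Fermi points are $p_+=0$ and $p_-=\pi$. A \emph{cell} is a pair $\{2j-1,2j\}$.\newline
\emph{(H)} Here $\Lambda$ is the honeycomb lattice with four flavors and $\Gamma$ is the set of centers of hexagons. Boundary conditions are periodic and $3\nmid N$. Let $\sigma(x)=\pm1$ label the two sublattices. Then $h_{xy}=-i\sigma(x)$ for neighbors of equal flavor, the other entries vanish, and $V=-\frac14\sum_x\gamma^1_x\gamma^2_x\gamma^3_x\gamma^4_x$. The Fermi points $p_+=-p_-$ are corners of the Brillouin zone. A \emph{cell} is a unit cell.
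\end{definition}

In (H) we write $V=\sum_{u}V(u)$, $u\in\Gamma/N\Gamma$, by sharing each site equally among its three hexagons. In both cases $H_\lambda=\sum_ue(u)$, where $e(u)$ is $\lambda V(u)$ plus one half of the hopping terms on the bonds adjacent to $u$. We may assume that $V(0)$ has no constant term.

The Bloch matrix $\hat h(k)$ vanishes at $p_\pm$ and satisfies $\|\hat h(k)^{-1}\|\le D/\mathrm{dist}(k,\{p_\pm\}+\Gamma^*)$. The momenta allowed by the boundary conditions stay at distance at least $1/(DN)$ from $p_\pm$. In particular, $H_0$ has a unique ground state.

\subsection{Entanglement Entropy}

Let $\Psi$ be a unit vector of definite parity and $A$ a set of cells. Denote by $\rho_A$ the density matrix of $\Psi$ on the matrix algebra generated by the $\gamma_x$ in $A$. The \emph{entanglement Hamiltonian} is the even element $K_A\doteq-\ln\rho_A$, set to zero on $\ker\rho_A$. The entropy is $S(A)\doteq\langle\Psi,K_A\Psi\rangle$.

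Given a partition of the cells, we can order them so that each part is consecutive. The Jordan--Wigner transformation then turns the $\rho_A$ of consecutive unions of parts into ordinary partial traces. We use this tacitly. For instance, the Schmidt decomposition gives $K_A\Psi=K_{A^c}\Psi$. A \emph{box} is a product of $d$ intervals of cells.

\begin{lemma}[Quasi-free case]\label{free}\mbox{}\newline
For the ground state of $H_0$ and a box $A$ of longest side $L$, one has $S_0(A)\le DL^{1/8}$ in \emph{(M)} and $S_0(A)\le DL$ in \emph{(H)}.
\end{lemma}

\begin{proof}
Let $P\doteq\mathbf 1[h>0]$ and let $P_A$ be its compression to $A$. As for any quasi-free state,
\begin{equation}\label{qf}
S_0(A)=\tfrac12\tr\eta(P_A)\ ,\qquad\eta(t)\doteq-t\ln t-(1-t)\ln(1-t)\le D\,(t-t^2)^{7/8}\ .
\end{equation}
A dyadic decomposition of the symbol of $P$ around $p_\pm$, with Poisson summation, gives $|P_{xy}|\le D(1+|x-y|)^{-d}$ for the torus distance. Hence
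\[
(P_A-P_A^2)_{xx}=\sum_{y\notin A}|P_{xy}|^2\le D\,\mathrm{dist}(x,A^c)^{-d}\ .
\]
By concavity of $t^{7/8}$, we get $S_0(A)\le D\sum_{x\in A}\mathrm{dist}(x,A^c)^{-7d/8}$, which gives both bounds.
\end{proof}

\section{Traces as Gaussian Berezin Integrals}\label{s3}

\subsection{Pfaffian Bounds}

Fix $\beta\ge N$. Points of $\mathbb R\times\Lambda$ are written $z=(\tau,x)$. The Grassmann field $\psi(z)$ is $\beta$-antiperiodic in time and has the spatial boundary conditions of the model. By a \emph{polynomial} we mean a possibly infinite sum
\[
F=\sum_{m\ \mathrm{even}}\int F_m(\dd z_1\cdots\dd z_m)\,\psi(z_1)\cdots\psi(z_m)\ ,
\]
where the kernels $F_m$ are antisymmetric finite complex measures on $(\mathbb R\times\Lambda)^m$. Note that kernels live on the covering space of the torus. The Gaussian integral $\int\dd\mu_C$ maps $\psi(z_1)\cdots\psi(z_m)$ to $\mathrm{Pf}[C(z_a,z_b)]$. If $C$ has finitely many Fourier modes, this is an ordinary Berezin integral.

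We call $\kappa$ a \emph{Pfaffian bound} of a covariance $C$ if
\[
\big|\mathrm{Pf}[\mathfrak M_{ab}\,C(z_a,z_b)]_{a,b=1}^m\big|\le\kappa^m
\]
for all points $z_a$ and all real positive semidefinite matrices $\mathfrak M$ with unit diagonal.

From now on, $C$ is the time-ordered two-point function of the Gibbs state of $H_0$, with $C(z,z)\doteq0$. It satisfies $(\partial_\tau+h)C=2\delta$.

\begin{proposition}[Pfaffian bounds]\label{pf}\mbox{}\newline
\emph{(i)} $C$ has Pfaffian bound $1$.\newline
\emph{(ii)} A $\Gamma$- and time-translation invariant covariance $C'$ with finitely many Fourier modes has Pfaffian bound $D\big((\beta N^d)^{-1}\sum_k\|\hat C'(k)\|\big)^{1/2}$.\newline
\emph{(iii)} Pfaffian bounds add when covariances are added.
\end{proposition}

\begin{proof}
(i) This is the argument of \cite[Section 5.1]{ABPM}, in continuous time. Write $\mathfrak M_{ab}=v_a\cdot v_b$ with real unit vectors $v_a$. Take one independent copy of the free system for each coordinate $i$, and put $B_a\doteq\sum_iv_{a,i}\gamma^{(i)}_{x_a}$. Then $\|B_a\|=1$. Let $\varrho$ be the Gibbs density matrix of all the copies. After ordering the times, Wick's rule identifies the Pfaffian with
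\[
\pm\tr(\varrho^{t_1}B_1\cdots\varrho^{t_m}B_m)\ ,\qquad t_a\ge0\ ,\quad\textstyle\sum_at_a=1\ .
\]
If times coincide, we average over their orderings. Since $\|\varrho^t\|_{\mathcal S_{1/t}}=1$, H\"older's inequality proves the claim.

(ii) The polar decomposition of $\hat C'$ gives $\mathfrak M_{ab}C'(z_a,z_b)=\langle f_a,g_b\rangle$, with vectors whose norms obey the stated bound. The Pfaffian is the Fock vacuum expectation of the ordered product of the operators $\mathsf a(f_b)+\mathsf a(g_b)^*$, where $\mathsf a$ denotes annihilation operators.

(iii) Expand the Pfaffian of a sum over the subsets of $\{1,\dots,m\}$.
\end{proof}

\subsection{Densities and Symmetries}

A \emph{density} is a polynomial $F$ regarded as anchored at the origin. Its translate to the anchor $(\tau,u)\in\mathbb R\times\Gamma$ is $F(\tau,u)$. Fix a real, rapidly decaying function $f$ on $\Gamma$ with $\sum f=1$. We require its Fourier transform to vanish near those points $p_\omega+p_{\omega'}$ that are not in $\Gamma^*$. Define
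\[
\bar F\doteq\int_0^\beta\dd\tau\sum_{u\in\Gamma/N\Gamma}F(\tau,u)\ ,\qquad F[\tau]\doteq\sum_{u\in\Gamma}f(u)F(\tau,u)\ .
\]

An even local operator is a linear combination of products of distinct $\gamma_x$. Replacing $\gamma_x$ by $\psi(0,x)$ makes it a density. We write $V$ and $e$ for the densities of $V(0)$ and $e(0)$. The Dyson series and Wick's rule give
\begin{equation}\label{trace}
\frac{\tr\ee^{-\beta H_\lambda}}{\tr\ee^{-\beta H_0}}=\int\dd\mu_C\,\ee^{-\lambda\bar V}\ ,\qquad\lambda\in\mathbb C\ .
\end{equation}
The same holds with even operators inserted at distinct imaginary times. The series converge by Proposition \ref{pf} (i).

A density is \emph{invariant} if it is fixed by the following substitutions:
\begin{itemize}
\item in (M), the reflection of Definition \ref{models};
\item in (H), the $SO(4)$ rotations of the flavors, the map $\psi(\tau,x)\mapsto i\sigma(x)\psi(-\tau,x)$, and the symmetries of the hexagon at the origin, those that exchange the sublattices being accompanied by the sign $\sigma(x)$.
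\end{itemize}
We also use the antilinear map $\Theta$ that replaces $\tau$ by $-\tau$ and reverses the order of the factors. The covariance $C$ and the densities $V,e$ are preserved by these substitutions and, for real $\lambda$, by $\Theta$.

\subsection{Tree Bounds}

Let $M\ge64$ and $\kappa\ge1$ be constants, to be chosen later, and put $\kappa_j\doteq\kappa M^{-dj/2}$. Define the weight $w_j\doteq\exp\sqrt{M^{-j}\,\mathrm{diam}\{0,z_1,\dots,z_m\}}$ and
\[
\|F\|_j\doteq\sum_{m\ge2}(3\kappa_j)^m\int w_j\,\dd|F_m|\ ,\qquad\|F\|_j'\doteq\sum_{m\ge0}\kappa_j^m\int w_j\,\dd|F_m|\ .
\]
The same expressions with $w_j$ replaced by $1$ are written $|F|_j$ and $|F|_j'$.

Suppose that $M^j\le DN$. Let $C_j$ be a covariance with Pfaffian bound $\kappa_j$ which is the sum over torus images, with the signs of the boundary conditions, of a translation-invariant kernel satisfying
\begin{equation}\label{decay}
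|C_j^\infty(z,z')|\le DM^{-dj}\exp\big(-2\sqrt{M^{-j}|z-z'|}\big)\ .
\end{equation}
Write $(\mu_j*F)(\psi)\doteq\int\dd\mu_{C_j}(\psi')F(\psi+\psi')$.

\begin{proposition}[One integration step]\label{tree}\mbox{}\newline
There is a constant $D_1$ with the following property. Let $W,F$ be densities without constant terms, and assume $\varepsilon\doteq D_1M^{(d+1)j}\|W\|_j\le1/2$. Put $TF\doteq\mu_j*(F\ee^{-\bar W})/\mu_j*\ee^{-\bar W}$.\newline
\emph{(i)} $\mu_j*\ee^{-\bar W}=\exp(-\overline{W'})$ for a density $W'$ with $\|W'\|_j'\le2\|W\|_j$.\newline
\emph{(ii)} $\|TF-\mu_j*F\|_j'\le2\varepsilon\|F\|_j$, $\|TF\|_j'\le2\|F\|_j$ and $|TF|_j'\le2|F|_j$.\newline
\emph{(iii)} If $F^{(1)},F^{(2)}$ are translates of $F$ whose anchors differ in time by $\tau\in[0,\beta/2]$, then
\[
\big|T(F^{(1)}F^{(2)})-TF^{(1)}\,TF^{(2)}\big|_j'\le D\,\ee^{-\sqrt{M^{-j}\tau}}\,\|F\|_j^2\ .
\]
\end{proposition}

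\begin{proof}
We use the Brydges--Kennedy formula \cite{BK,AR,SW}. It expresses the truncated expectation of $p+1$ even polynomials as a sum over trees on $p+1$ vertices. Each edge contracts one field at each of its ends with $C_j$. The remaining fields are either left external or integrated with the covariance $\mathfrak M_{vv'}C_j$, where $v,v'$ are their vertices. Finally, $\mathfrak M$ is averaged with a probability measure on positive semidefinite matrices with unit diagonal.

Put $F$ at the root and $\bar W$ at the other $p$ vertices. Summing over the images in each edge unfolds the $p$ integrated anchors to $\mathbb R\times\Gamma$. The result is a density. By subadditivity of the square root, its weight is at most the product of the weights of the vertices and of the factors $\exp\sqrt{M^{-j}|z-z'|}$ of the edges. By (\ref{decay}), each anchor integration therefore costs $DM^j$.

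A vertex with $m$ fields and degree $n$ contributes, by the Pfaffian bound, at most
\[
\frac{m!}{(m-n)!}(2\kappa_j)^{m-n}\le n!\,\kappa_j^{-n}(3\kappa_j)^m\ .
\]
By Cayley's formula, the sum over trees of $\prod_vn_v!$ is at most $8^pp!$. For suitable $D_1$, the truncated expectation thus has $\|\cdot\|_j'$-norm at most $p!\,\varepsilon^p\|F\|_j$. The same estimate holds without weights. Summing with coefficients $(-1)^p/p!$ gives (ii). Taking $F=W$ and coefficients $(-1)^p/(p+1)!$ gives (i). The identities hold as power series in $W$, and these series converge absolutely.

For (iii), the trees have two vertices with fixed anchors. Remove one edge on the path between them, and integrate the two resulting rooted trees as above. Since $M^j\le DN\le D\beta$, the removed edge is at most $DM^{-dj}\exp(-\sqrt{M^{-j}t})$, where $t$ is the periodic time distance of its ends. Together with the weights along the path, this yields the factor $\exp(-\sqrt{M^{-j}\tau})$. The remaining sum is bounded by $D\sum_p(p+1)\varepsilon^p\|F\|_j^2$.
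\end{proof}

\section{Multiscale Analysis}\label{s4}

\subsection{Local Parts of Densities}

Fix a function $0\le\chi\le1$ of Gevrey class $3/2$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Momenta $k$ now include the frequency $k_0$, and $p_\omega$ has frequency zero. For $j\ge1$ let $\chi_j(k)\doteq\sum_\omega\chi(M^j|k-p_\omega|)$, extended $\Gamma^*$-periodically.

A field is \emph{of scale $j$} if its momenta lie in the support of $\chi_j$. For large $M$, such a field has the form
\[
\psi(z)=\sum_{\omega=\pm}\ee^{ip_\omega\cdot z}\psi_{\alpha,\omega}(z)\ ,
\]
where $\alpha$ is the class of $x$ modulo $\Gamma$. The envelopes $\psi_{\alpha,\omega}$ are smooth functions on $\mathbb R^{1+d}$. They are obtained by convolving the restriction of $\ee^{-ip_\omega\cdot z}\psi$ to the class $\alpha$ with $g_j\doteq M^{-(d+1)j}g(M^{-j}\,\cdot)$, where $\hat g(q)$ is a fixed multiple of $\chi(|q|/2)$.

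Consider the linear combinations of the products
\[
\psi_{\alpha',\omega'}(0)\,\psi_{\alpha,\omega}(0)\ ,\qquad\psi_{\alpha',\omega'}(0)\,\partial_\mu\psi_{\alpha,\omega}(0)\ ,\qquad p_\omega+p_{\omega'}\in\Gamma^*\ ,\quad0\le\mu\le d\ .
\]
Let $\cQ$ be the space of invariant ones, with any fixed norm $|\cdot|$. Two densities are \emph{equivalent at scale $j$} if they have the same $\bar F$ and the same $F[\tau]$ on fields of scale $j$.

\begin{lemma}[Localization]\label{loc}\mbox{}\newline
\emph{(i)} $\dim\cQ\le2$, and every monomial of an element $Q\in\cQ$ contains a derivative. Represented by means of $g_j$, it satisfies $\|Q\|_j\le DM^{-(d+1)j}|Q|$.\newline
\emph{(ii)} An invariant density $F$ is equivalent at scale $j+1$ to $F_0+\cL F+\cR F$. Here $F_0$ is its constant term, $\cL F\in\cQ$, $\cR F$ is invariant, and
\[
|\cL F|\le DM^{(d+1)j}\|F\|_j'\ ,\qquad\|\cR F\|_{j+1}\le D_0M^{-d-2}\|F\|_j'\ ,
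\]
with $D_0$ independent of $M$ and $\kappa$. The maps $\cL,\cR$ are linear and commute with $\Theta$, and $\cL\cR=0$.
\end{lemma}

\begin{proof}
(i) In (M) we have $\omega'=\omega$ and $\psi_\omega(0)^2=0$. This leaves the four monomials $\psi_\omega\partial_\mu\psi_\omega$. The reflection exchanges the two values of $\omega$, so there is at most one invariant for each $\mu$.

In (H) we have $\omega'=-\omega$. By $SO(4)$ invariance the flavors are contracted, so we label envelopes by $(\sigma,\omega)$. The time reflection allows two equal sublattices only with $\partial_0$, and two different sublattices only without $\partial_0$. The rotation by $2\pi/3$ multiplies $\psi_{\sigma,\omega}(0)$ by $\zeta^{\sigma\omega}$, where $\zeta$ is a primitive cube root of unity. Hence two different sublattices require exactly one of the derivatives $\partial_1\pm i\partial_2$, with a sign fixed by $\sigma\omega$. For each label $(\sigma,\omega)$ there remain
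\[
\psi_{\sigma,-\omega}\,\partial_0\psi_{\sigma,\omega}\qquad\text{and}\qquad\psi_{-\sigma,-\omega}\,(\partial_1\pm i\partial_2)\psi_{\sigma,\omega}\ .
\]
The symmetries of the hexagon permute the four labels transitively. So there is at most one invariant of each kind. The norm bound follows by scaling.

(ii) Terms with $m\ge6$ fields, and terms with $m=4$ in (H), are put into $\cR F$ unchanged. Passing from $\|\cdot\|_j'$ to $\|\cdot\|_{j+1}$ multiplies them by at most $(3M^{-d/2})^m\le3^6M^{-d-2}$.

In the other terms, write each field through its envelopes and Taylor expand $g_{j+1}(z-z')$ at $z=0$. For $s\le2$, the term or the remainder of order $s$ has an $L^1$-norm in $z'$, with weight $\exp\sqrt{M^{-j-1}|z'|}$, of at most
\begin{equation}\label{taylor}
D\,(M^{-j-1}|z|)^s\exp\sqrt{M^{-j-1}|z|}\ .
\end{equation}
Here $D$ does not depend on $M$. At most four fields occur and $M\ge64$, so the exponentials multiply to at most $w_j^{1/2}$. The other factor $w_j^{1/2}$ absorbs the powers of $M^{-j}|z|$. Each order of the expansion thus gains $M^{-1}$.

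For $m=4$ in (M), the term of order zero is a product of four factors chosen from $\psi_\pm(0)$, so it vanishes. The total gain is $M^{-2}M^{-1}$.

For $m=2$, the terms with $p_\omega+p_{\omega'}\notin\Gamma^*$ contribute neither to $\bar F$ nor to $F[\tau]$ when $M$ is large, by the choice of $f$. We discard them. In the other terms, the Taylor polynomial of total order at most one defines $\cL F$. The rest goes into $\cR F$ and gains $M^{-d}M^{-2}$.

All these operations commute with the symmetries. Thus $\cL F\in\cQ$. Its coefficients are first moments of $F_2$ multiplied by phases, which gives the bound on $|\cL F|$. Finally, $\hat g$ is constant near $0$. So the Fourier transform of $(\cR F)_2$ vanishes to second order at the retained pairs of Fermi points, that is, $\cL\cR=0$.
\end{proof}

\subsection{Flow of the Interaction and of Insertions}

Set $\nu\doteq d+9/5$ and fix a large $M$ with $M^{1/5}\ge4D_0$.

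\begin{proposition}[Multiscale bounds]\label{flow}\mbox{}\newline
There are $\kappa$ and $\epsilon>0$ such that the following holds for every invariant density $W$ without constant term and with $\|W\|_0\le\epsilon$.\newline
\emph{(i)} $\int\dd\mu_C\,\ee^{-\bar W}=\exp(\beta N^d\,\mathfrak p(W))$, where $\mathfrak p$ is analytic and $|\mathfrak p|\le D$. As $N\to\infty$, $\mathfrak p(W)$ converges to a limit, uniformly in $\beta\ge N$.\newline
\emph{(ii)} There is a linear map $F\mapsto Q(F)$ from invariant densities to $\cQ$, analytic in $W$, with $|Q(F)|\le D\|F\|_0$. It commutes with $\Theta$ if $\Theta W=W$. For $W=0$ and quadratic $F$, $Q(F)=\cL F$.\newline
\emph{(iii)} If $Q(F)=0$, then, for the normalized integral with weight $\ee^{-\bar W}$,
\[
|\langle F[\tau];F[0]\rangle|\le D\,\|F\|_0^2\,\tau^{-2\nu}\ ,\qquad1\le\tau\le\beta/2\ .
\]
\end{proposition}

\begin{proof}
\step{1} We construct covariances $C_{\ge j}$ and densities $W_j$ so that the integral in (i) is a multiple of $\int\dd\mu_{C_{\ge j}}\exp(-\overline{W_j})$. Start with $W_0=W$, $C_{\ge0}=C$ and $\Omega_0(k)\doteq(ik_0+\hat h(k))/2$. At step $j$, put
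\[
\hat C_j\doteq\hat C_{\ge j}-\chi_{j+1}\Omega_j^{-1}\ .
\]
Integrating $C_j$ by Proposition \ref{tree} gives a density $W_j'$ and a map $T_j$. The remaining field is of scale $j+1$. The quadratic form $\overline{\cL W_j'}$ equals $\frac12\int\psi\,l_j\psi$, where the symbol $l_j(k)$ is linear in $k-p_\omega$ near $p_\omega$. We absorb it into the Gaussian integral and set
\[
\Omega_{j+1}\doteq\Omega_j+l_j\ ,\qquad\hat C_{\ge j+1}\doteq\chi_{j+1}(\Omega_j+\chi_{j+1}l_j)^{-1}\ ,\qquad W_{j+1}\doteq\cR W_j'\ .
\]
We stop at the first $J$ for which $\chi_J$ vanishes on all allowed momenta. Then $M^J\le DN$. Every step preserves the symmetries.

\step{2} Suppose that $\sum_{i<j}|\cL W_i'|$ is smaller than a suitable constant. The inverses above are then $\mathcal O(|k-p_\omega|^{-1})$. For $j\ge1$, the function $q\mapsto M^{-j}\hat C_j(p_\omega+M^{-j}q)$, considered near $p_\omega$, is supported in $1/(2M)\le|q|\le1$. It is bounded in the Gevrey class $3/2$, uniformly in $j$. Its Fourier transform therefore decays like $\exp(-|y|^{2/3}/D)$, which gives (\ref{decay}). The support of $\chi_j$ contains at most $D\beta N^dM^{-(d+1)j}$ allowed momenta. So Proposition \ref{pf} (ii) gives the Pfaffian bound $DM^{-dj/2}$.

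For $j=0$, the Pfaffian bound follows from all three parts of Proposition \ref{pf}, after summing $\|\chi_1\Omega_0^{-1}\|$ over dyadic shells. To get (\ref{decay}), subtract $2/(ik_0+1)$ from $\hat C_0$. The subtracted kernel is $2\delta_{xy}\mathbf 1[\tau>0]\ee^{-\tau}$. The difference obeys Gevrey bounds with the additional integrable factor $(1+k_0^2)^{-1}$.

We now fix $\kappa$ so that $\kappa_j$ is a Pfaffian bound for all $j$. If $\epsilon$ is small, Proposition \ref{tree} and Lemma \ref{loc} give inductively
\begin{equation}\label{Wj}
\|W_j\|_j\le M^{-\nu j}\|W\|_0\ ,\qquad\varepsilon_j+|\cL W_j'|\le DM^{-4j/5}\|W\|_0\ ,
\end{equation}
where $\varepsilon_j\doteq D_1M^{(d+1)j}\|W_j\|_j$. These bounds reproduce the smallness assumptions, so the induction closes.

\step{3} Scale $j$ contributes two terms to $\mathfrak p$: minus the constant term of $W_j'$, and
\[
(2\beta N^d)^{-1}\sum_k\tr\ln(1+\chi_{j+1}\Omega_j^{-1}l_j)\ .
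\]
Both are analytic and $\mathcal O(M^{-\nu j})$. For fixed $j$ they converge as $N\to\infty$, by induction on $j$. Indeed, if $W_j$ and the $l_i$, $i<j$, converge, the only other dependence of the unfolded tree expansion on $(\beta,N)$ is in its Pfaffians. These are bounded and converge pointwise, so dominated convergence applies to $W_j'$. The displayed expression is a Riemann sum. This proves (i).

\step{4} For an invariant density $F$, we construct effective insertions $F^j=Q_j+R_j$ with $Q_j\in\cQ$, dropping constants throughout. Start with $Q_0=0$ and $R_0=F$. Since $\mu_j*Q_j-Q_j$ is constant, $T_jF^j=Q_j+R_j'$ with
\[
R_j'\doteq T_jR_j+(T_jQ_j-\mu_j*Q_j)\ .
\]
Put $Q_{j+1}\doteq Q_j+\cL R_j'$ and $R_{j+1}\doteq\cR R_j'$. With $r_j\doteq M^{\nu j}\|R_j\|_j$, Proposition \ref{tree} (ii), Lemma \ref{loc} and (\ref{Wj}) yield
\[
r_{j+1}\le\tfrac12r_j+D\epsilon|Q_j|\ ,\qquad|Q_{j+1}-Q_j|\le DM^{-4j/5}(r_j+\epsilon|Q_j|)\ .
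\]
For small $\epsilon$ it follows that $r_j+|Q_j|\le D\|F\|_0$. Then $Q(F)\doteq Q_J$ has the properties in (ii), the last one because $\cL\cR=0$. If $Q_J=0$, summing backwards gives $|Q_j|\le DM^{-4j/5}\|F\|_0$. Hence
\begin{equation}\label{Fj}
\|F^j\|_j\le DM^{-\nu j}\|F\|_0\ .
\end{equation}

\step{5} Let $\langle\cdot\rangle_j$ be the normalized integral at step $j$, and put
\[
B_j\doteq T_j(F^j[\tau]F^j[0])-T_jF^j[\tau]\;T_jF^j[0]\ .
\]
By construction,
\[
\langle F^j[\tau];F^j[0]\rangle_j=\langle B_j\rangle_{j+1}+\langle F^{j+1}[\tau];F^{j+1}[0]\rangle_{j+1}\ ,
\]
and the last term vanishes for $j+1=J$.

Every polynomial $B$ satisfies $|\langle B\rangle_{j+1}|\le2|B|_j'$. To see this, apply $T_{j+1},T_{j+2},\dots$ in turn, removing the constant term each time. As $|B|_{i+1}\le9M^{-d}|B|_i'$, Proposition \ref{tree} (ii) shows that each step at least halves the norm. Proposition \ref{tree} (iii), (\ref{Fj}) and $\sum|f|<\infty$ now give
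\[
|\langle F[\tau];F[0]\rangle|\le D\|F\|_0^2\sum_{j\ge0}M^{-2\nu j}\ee^{-\sqrt{M^{-j}\tau}}\le D\|F\|_0^2\,\tau^{-2\nu}\ .\qedhere
\]
\end{proof}

\subsection{Low-Energy Excitations Created by the Interaction}

\begin{theorem}[Spectral bound]\label{spectral}\mbox{}\newline
There is $\lambda_0>0$ such that, for real $|\lambda|\le\lambda_0$ and all large $N$, $H_\lambda$ has a unique ground state $\Psi$, of energy $E$. Moreover, there is a real number $v$ with $|v|\le D$ such that the self-adjoint operators
\[
X(u)\doteq\sum_{u'\in\Gamma}f(u')\big(V(u+u')-v\,e(u+u')\big)
\]
satisfy $\sum_uX(u)=V-vH_\lambda$ and
\begin{equation}\label{spec}
\big\|\mathbf 1[0<H_\lambda-E\le t]\,X(u)\Psi\big\|\le Dt^\nu\ ,\qquad t>0\ .
\end{equation}
\end{theorem}

\begin{proof}
\step{1} Fix $N$. By (\ref{trace}) and Proposition \ref{flow} (i), $-\beta^{-1}\ln\tr\ee^{-\beta H_\lambda}$ is holomorphic on a disc independent of $N$, and bounded there uniformly in $\beta$. Along a subsequence $\beta\to\infty$ it converges to a holomorphic function $E(\lambda)$.

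Near a real point, the eigenvalues of $H_\lambda$ are holomorphic functions $E_i$, by Rellich's theorem. For real $\lambda$, $E=\min_iE_i$, so $E$ coincides with one of them. On the dense set where distinct branches have distinct real parts, $\mathrm{Re}\,E=\min_i\mathrm{Re}\,E_i$. Thus $\mathrm{Re}(E_i-E)\ge0$ on a complex neighborhood. By the minimum principle, $E_i-E$ vanishes either identically or nowhere. The ground state multiplicity is therefore locally constant, and it is $1$ at $\lambda=0$.

\step{2} Let $b$ be a smooth real even function supported in $[-1,1]$, with integral $1$. Define the density
\[
Y\doteq\sum_x\psi(0,x)\int\dd t\,b(t)\Big((\partial_t+h)\psi+2\lambda\frac{\delta\bar V}{\delta\psi}\Big)(t,x)\ ,
\]
where $\partial_t$ is moved onto $b$ and $\delta/\delta\psi$ is the left derivative. In (M) the sum has the single term $x=0$. In (H) it runs over the corners of the hexagon at the origin and over all flavors. The density $Y$ is invariant, $\Theta Y=Y$, and $\|Y\|_0\le D$.

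We use Gaussian integration by parts, with $(\partial_\tau+h)C=2\delta$. It shows that, under the interacting integral, the bracket acts as $2\delta/\delta\psi(t,x)$ on the other insertions. If these have no fields at times in $[-1,1]$, it acts only on $\psi(0,x)$ and produces a constant. Hence $Y$ is uncorrelated with all such insertions.

\step{3} At $\lambda=0$, the quadratic forms $\overline{\cL e}$ and $\overline{\cL Y}$ are non-zero multiples of the linearizations of $\hat h$ and of $ik_0+\hat h$ at the Fermi points. They are linearly independent, so $\cL e,\cL Y$ form a basis of $\cQ$.

Now take $W=\lambda V$. By Proposition \ref{flow} (ii) and Cauchy's estimate, $Q(e)$ and $Q(Y)$ differ from this basis by $\mathcal O(\lambda)$, uniformly in $\beta$ and $N$. For small $\lambda_0$ there are thus unique, uniformly bounded $v,v'$ with
\[
Q(V-v\,e-v'Y)=0\ .
\]
They are real, because $Q(V)$, $Q(e)$ and $Q(Y)$ are fixed by $\Theta$.

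Apply Proposition \ref{flow} (iii) to this density. For $\tau>2$, the terms containing $Y$ vanish by Step 2. Let $\beta\to\infty$ along a subsequence on which $v$ converges. By Step 1,
\[
\langle X(u)\Psi,\ee^{-\tau(H_\lambda-E)}X(u)\Psi\rangle-\langle\Psi,X(u)\Psi\rangle^2\le D\tau^{-2\nu}\ ,\qquad\tau>2\ .
\]
The choice $\tau=1/t$ gives (\ref{spec}) for $t<1/2$. For larger $t$, use $\|X(u)\|\le D$.
\end{proof}

\section{Bounds on Entanglement Hamiltonians}\label{s5}

In this section $\Psi$ is any unit vector of definite parity. For sets of cells $\emptyset\ne B\subset A$, define
\[
\xi(B,A)\doteq(K_A-K_{A\setminus B})\Psi\ .
\]
Let $n_B$ be the dimension of the Fock space of $B$, so that $\ln n_B\le D|B|$. Neither of the next two bounds involves the size of $A$.

\begin{lemma}[H\"older bound]\label{holder}\mbox{}\newline
$\|\xi(B,A)\|^2\le D\,|B|\,(1+S(B))$.
\end{lemma}

\begin{proof}
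Use the indices $1,2,3$ for $A\setminus B$, $B$, $A^c$. Then $\xi(B,A)=(K_3-K_1)\Psi$. The operators $K_1,K_2,K_3$ commute, so in the state $\Psi$ they are jointly distributed random variables.

View $\Psi$ as a matrix from the third tensor factor to the first two. By the Schmidt decomposition, $\rho_3^{-1/2}\Psi$ is then a partial isometry $U$. H\"older's inequality gives
\[
\mathbb E\,\ee^{K_3-K_1-K_2}=\|(\rho_1\otimes\rho_2)^{1/2}U\|_{\mathcal S_2}^2\le\|(\rho_1\otimes\rho_2)^{1/2}\|_{\mathcal S_2}^2\|U\|_{\mathcal S_\infty}^2=1\ .
\]
The same holds with $1$ and $3$ exchanged. So $|K_3-K_1|>K_2+t$ has probability at most $2\ee^{-t}$, and $\|\xi(B,A)\|\le(\mathbb EK_2^2)^{1/2}+2$.

Put $t_0\doteq2+2\ln n_B$. Since $p\ln^2p$ increases on $(0,\ee^{-2}]$, splitting according to whether $K_2\le t_0$ gives
\[
\mathbb EK_2^2\le t_0S(B)+n_Bt_0^2\ee^{-t_0}\le t_0S(B)+D\ .\qedhere
\]
\end{proof}

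The second lemma is needed only for the constant term in (\ref{cc}). Its proof adapts the resolvent method of Petz \cite{Petz}, in the quantitative form due to Carlen and Vershynina \cite{CV}.

\begin{lemma}[Dependence on the larger region]\label{cmi}\mbox{}\newline
Let $B\subset\tilde A\subset A$ and $I\doteq S(\tilde A)-S(\tilde A\setminus B)-S(A)+S(A\setminus B)$. Then, for all $\theta\ge1$,
\[
\|\xi(B,A)-\xi(B,\tilde A)\|\le(2I\ln\theta)^{1/2}+4(n_B/\theta)^{1/2}\ .
\]
\end{lemma}

\begin{proof}
Both sides are continuous in $\Psi$. After enlarging the Hilbert space of $A^c$, we may thus assume that $\rho_A$ is invertible. Identify $\Psi$ with the Hilbert--Schmidt operator $\rho_A^{1/2}$, and put $\tilde\Psi\doteq\rho_{\tilde A}^{1/2}$. On the respective Hilbert--Schmidt spaces, define the positive operators
\[
\Delta Z\doteq\rho_{A\setminus B}\,Z\,\rho_A^{-1}\ ,\qquad\tilde\Delta Z\doteq\rho_{\tilde A\setminus B}\,Z\,\rho_{\tilde A}^{-1}\ ,
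\]
and the isometry $U(Z\tilde\Psi)\doteq Z\Psi$. Computing quadratic forms gives $U^*\Delta U=\tilde\Delta$. Moreover, $\xi(B,A)=(\ln\Delta)\Psi$ and $\xi(B,\tilde A)=U(\ln\tilde\Delta)\tilde\Psi$.

Let $y_t\doteq(t+\Delta)^{-1}\Psi-U(t+\tilde\Delta)^{-1}\tilde\Psi$. The integral formula for the logarithm and a direct expansion give
\[
\xi(B,\tilde A)-\xi(B,A)=\int_0^\infty y_t\,\dd t\ ,\qquad\langle\Psi,y_t\rangle=\langle y_t,(t+\Delta)y_t\rangle\ge t\|y_t\|^2\ .
\]
Hence $\int_0^\infty t\|y_t\|^2\dd t\le I$. By the Cauchy--Schwarz inequality, the integral of $y_t$ over $[1/\theta,\theta]$ has norm at most $(2I\ln\theta)^{1/2}$.

The rest of the integral is a signed sum of the four vectors $\ln(1+\Delta^{\pm1}/\theta)\Psi$ and $U\ln(1+\tilde\Delta^{\pm1}/\theta)\tilde\Psi$. We have $\langle\Psi,\Delta\Psi\rangle=n_B$. Also $\langle\Psi,\Delta^{-1}\Psi\rangle=\tr(\rho_A^2\rho_{A\setminus B}^{-1})\le n_B$, because $\rho_A\le n_B\,\mathbf 1_B\otimes\rho_{A\setminus B}$. The same holds for $\tilde\Delta$. Since $\ln(1+s)\le\sqrt s$, each of the four vectors has norm at most $(n_B/\theta)^{1/2}$.
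\end{proof}

\section{Entanglement Entropy of the Interacting Ground States}\label{s6}

\subsection{Quasi-Adiabatic Continuation without a Gap}

From now on $\Psi$ is the ground state of $H_\lambda$, with $|\lambda|\le\lambda_0$. Being unique, it has definite parity, defines a translation-invariant state and depends analytically on $\lambda$. We choose its phase so that $\langle\Psi,\partial_\lambda\Psi\rangle=0$.

Assign to each anchor $u$ a nearby cell, compatibly with translations of cells. The \emph{window} $\mathcal W_r(u)$ is the box of cells whose coordinates differ from those of that cell by at most $r$.

\begin{lemma}[Local generators]\label{gen}\mbox{}\newline
There are even self-adjoint operators $G_r(u)$, $r\in\{1,2,4,\dots\}$, supported in $\mathcal W_r(u)$ and covariant under translations of cells, such that
\[
\partial_\lambda\Psi=i\sum_{r,u}G_r(u)\Psi\ ,\qquad\|G_r(u)\Psi\|\le Dr^{-d-3/4}\ .
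\]
\end{lemma}

\begin{proof}
Put $\phi_0(s)\doteq(1-\chi(|s|))/s$ and $\phi_j(s)\doteq(\chi(2^{j-1}|s|)-\chi(2^j|s|))/s$ for $j\ge1$. These odd functions vanish near $0$, and their sum is $1/s$ for $s\neq0$. There are real functions $\Phi_j$ with
\[
\int\Phi_j(t)\ee^{its}\dd t=i\phi_j(s)\ ,\qquad\int_{|t|\ge t_0}|\Phi_j(t)|\,\dd t\le D_m2^j(1+2^{-j}t_0)^{-m}
\]
for all $m$ and $t_0\ge0$. Define
\[
G^j(u)\doteq\int\Phi_j(t)\,\ee^{itH_\lambda}X(u)\ee^{-itH_\lambda}\,\dd t\ .
\]
For fixed $N$ and $\lambda$, only finitely many of these operators are non-zero. We have $iG^j(u)\Psi=-\phi_j(H_\lambda-E)X(u)\Psi$ and $\sum_uX(u)=V-vH_\lambda$. First-order perturbation theory therefore gives $\partial_\lambda\Psi=i\sum_{j,u}G^j(u)\Psi$. By (\ref{spec}),
\begin{equation}\label{Gj}
\|G^j(u)\Psi\|\le D\,2^{-j(d+4/5)}\ .
\end{equation}

Let $\Pi_n$ be the trace-preserving conditional expectation onto the algebra of $\mathcal W_{2^n}(u)$. By the Lieb--Robinson bound for finite-range fermion systems \cite{NSY}, the time-$t$ evolution of $V(u)$ or $e(u)$ is within $D\ee^{D|t|-r/D}$ of the algebra of $\mathcal W_r(u)$. Together with the decay of $f$ and $\Phi_j$, this gives
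\[
\|G^j(u)-\Pi_nG^j(u)\|\le D_m\,2^j\,2^{-m(n-j)}\ ,\qquad n\ge j\ .
\]
Put $n_j\doteq\lceil1.01j\rceil$. For $m$ large, the right-hand side is at most $D2^{-4n}$ whenever $n\ge n_j$. Define
\[
G_{2^n}(u)\doteq\sum_{j:\,n_j=n}\Pi_nG^j(u)+\sum_{j:\,n_j<n}(\Pi_n-\Pi_{n-1})G^j(u)\ .
\]
Summing over $n$ gives $\sum_jG^j(u)$. The second sum has norm at most $Dn2^{-4n}$. The first has at most one term, which is bounded on $\Psi$ by means of (\ref{Gj}), since $d+4/5\ge1.01\,(d+3/4)$ for $d\le2$.
\end{proof}

\subsection{Area Law}

\begin{theorem}[The interaction changes the entropy by a boundary term]\label{area}\mbox{}\newline
For the models of Definition \ref{models}, real $|\lambda|\le\lambda_0$, all large $N$ and every box $A$ of longest side $L$,
\[
|S_\lambda(A)-S_0(A)|\le D\,|\lambda|\,L^{d-1}\ .
\]
In particular, the ground state of the half-filled honeycomb Hubbard model satisfies the area law $S_\lambda(A)\le DL$.
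\end{theorem}

\begin{proof}
The eigenvalues of $\rho_A$ are analytic in $\lambda$. So $S_\lambda(A)$ is continuous and, outside a finite set of $\lambda$,
\begin{equation}\label{rate}
\partial_\lambda S_\lambda(A)=2\,\mathrm{Re}\langle K_A\Psi,\partial_\lambda\Psi\rangle=\sum_{r,u}\langle\Psi,i[K_A,G_r(u)]\Psi\rangle\ .
\end{equation}
A term vanishes if its window lies in $A^c$. It also vanishes if the window lies in $A$, since $K_A\Psi=K_{A^c}\Psi$. At most $Dr\max(r,L)^{d-1}$ anchors remain for each $r$.

For such an anchor, let $B\doteq A\cap\mathcal W_r(u)$. As $K_{A\setminus B}$ commutes with $G_r(u)$,
\begin{equation}\label{term}
\langle\Psi,i[K_A,G_r(u)]\Psi\rangle=2\,\mathrm{Re}\langle\xi(B,A),iG_r(u)\Psi\rangle\ .
\end{equation}
Let $\Sigma$ be the supremum of $S_\lambda(A)/L^{d-3/4}$ over all boxes and all $|\lambda|\le\lambda_0$. It is finite for fixed $N$. The set $B$ is a union of at most $2^d$ boxes with sides at most $D\min(r,L)$. By subadditivity of the entropy and Lemma \ref{holder},
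\[
\|\xi(B,A)\|\le D(1+\Sigma)^{1/2}\min(r,L)^{d-3/8}\ .
\]
By Lemma \ref{gen}, the terms of (\ref{rate}) with a given $r$ therefore add up, in absolute value, to at most
\begin{equation}\label{scale}
D(1+\Sigma)^{1/2}\,r^{1/4-d}\max(r,L)^{d-1}\min(r,L)^{d-3/8}\le D(1+\Sigma)^{1/2}L^{d-1}r^{-1/8}\ .
\end{equation}
Summing over dyadic $r$ and integrating in $\lambda$, we get
\[
|S_\lambda(A)-S_0(A)|\le D|\lambda|(1+\Sigma)^{1/2}L^{d-1}\ .
\]
With Lemma \ref{free}, this implies $\Sigma\le D+D(1+\Sigma)^{1/2}$. Hence $\Sigma\le D$ uniformly in $N$, and both assertions follow.
\end{proof}

\subsection{The Calabrese--Cardy Formula}

In (M), let $S_{\lambda,N}(L)$ be the entropy of an interval of $L$ cells in the ring of $N/2$ cells. Put $\delta_{\lambda,N}(L)\doteq S_{\lambda,N}(L)-S_{0,N}(L)$.

\begin{theorem}[Calabrese--Cardy formula for interacting Majorana chains]\label{main}\mbox{}\newline
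Consider any model \emph{(M)} with real $|\lambda|\le\lambda_0$.\newline
\emph{(i)} For all large $N$ and $1\le R\le L\le N/4$,
\[
|\delta_{\lambda,N}(L)-\delta_{\lambda,N}(R)|\le D\,|\lambda|\,R^{-1/9}\ .
\]
\emph{(ii)} The ground states converge on local observables as $N\to\infty$. There is a number $s(\lambda)$, with $|s(\lambda)-s(0)|\le D|\lambda|$, such that the limit state satisfies
\[
S_\lambda(L)=\tfrac16\ln L+s(\lambda)+o(1)\ ,\qquad L\to\infty\ .
\]
\end{theorem}

\begin{proof}
(i) We compare (\ref{rate}) for intervals $A$ and $\tilde A$ of lengths $L$ and $R$. By (\ref{scale}), the terms with $r>R^{8/9}/10$ contribute at most $DR^{-1/9}$ in both cases.

For smaller $r$, a window crosses at most one endpoint of each interval. We treat left and right endpoints separately. By translation invariance, we may assume that $\tilde A\subset A$ and that the two intervals share the endpoint in question. The two sums then contain the same generators, with the same sets $B$, and $|B|\le2r$.

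Abbreviate $S\doteq S_{\lambda,N}$. By strong subadditivity \cite{LR} and translation invariance, $S$ is concave. It vanishes at $0$ and satisfies $S(L)=S(N/2-L)$, so it is non-decreasing up to $N/4$. The quantity $I$ of Lemma \ref{cmi} thus obeys
\[
I\le S(R)-S(R-|B|)\le|B|\,S(R)/R\le DrR^{-3/4}\ ,
\]
where we used $\Sigma\le D$. The choice $\theta=n_BR$ gives
\[
\|\xi(B,A)-\xi(B,\tilde A)\|\le DrR^{-1/3}\ .
\]
By (\ref{term}) and Lemma \ref{gen}, these terms contribute to the difference of the two derivatives at most
\[
D\sum_{r\le R^{8/9}}r\cdot r^{-7/4}\cdot rR^{-1/3}\le DR^{-1/9}\ ,
\]
the sum being over dyadic $r$. Integration in $\lambda$ proves (i).

(ii) We may assume that $\lambda_0\|V\|_0<\epsilon$. Odd observables have zero expectation. The ground state is reflection invariant, so it suffices to consider even local observables $F$ that are reflection invariant and have no constant term. By translation invariance and (\ref{trace}), the Gibbs expectation of $F$ is $-\partial_t\mathfrak p(\lambda V+tF)|_{t=0}$. By Proposition \ref{flow} (i) and Cauchy's formula, this converges as $N\to\infty$, uniformly in $\beta\ge N$. Hence the ground states converge locally.

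We may now let $N\to\infty$ in (i) and in Theorem \ref{area}. It follows that $S_\lambda(L)-S_0(L)$ is a Cauchy sequence in $L$, bounded by $D|\lambda|$.

It remains to identify $S_0(L)$. Let $P_m$ be the $m\times m$ Toeplitz matrix whose symbol is the indicator function of a half circle. The result of Jin and Korepin \cite{JK} for the half-filled XX chain is
\[
\tr\eta(P_m)=\tfrac13\ln m+\mathrm{const}+o(1)\ .
\]
In (M), $\hat h(k)=2\sin k$. So (\ref{qf}) gives $S_0(L)=\frac12\tr\eta(P_{2L})$, which completes the proof.
\end{proof}

Assertion (i) also covers intervals that occupy a fixed fraction of the ring. As $N\to\infty$, the dependence of the entropy on that fraction is the same as for the free chain.

\section{Spin and Electron Forms of the Models}\label{s7}

Let $\mathsf X_j,\mathsf Y_j,\mathsf Z_j$ be Pauli matrices. Set $\gamma_{2j-1}=\mathsf X_1\cdots\mathsf X_{j-1}\mathsf Z_j$ and $\gamma_{2j}=\mathsf X_1\cdots\mathsf X_{j-1}\mathsf Y_j$. The ground state of (M) lies in the sector $\prod_j\mathsf X_j=1$ at $\lambda=0$, and hence for all $|\lambda|\le\lambda_0$. In this sector, $H_0$ is the periodic critical Ising chain in a transverse field, and the shift $x\mapsto x+1$ is the Kramers--Wannier duality. The entropy of $L$ cells is that of $L$ consecutive spins. For $V=\sum_x\gamma_x\gamma_{x+1}\gamma_{x+2}\gamma_{x+3}$ one gets
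\[
H_\lambda=-\frac12\sum_j(\mathsf X_j+\mathsf Z_j\mathsf Z_{j+1})-\lambda\sum_j(\mathsf X_j\mathsf X_{j+1}+\mathsf Z_j\mathsf Z_{j+2})\ ,
\]
the model studied numerically in \cite{RZFA}. The chain of O'Brien and Fendley \cite{OF}, with $V(0)=\gamma_{-2}\gamma_{-1}\gamma_1\gamma_2$, is another example.

In (H), put $c_{x\uparrow}=(\gamma_x^1+i\gamma_x^2)/2$ and $c_{x\downarrow}=(\gamma_x^3+i\gamma_x^4)/2$, with an extra factor $i$ when $\sigma(x)=-1$. With $n_{xs}\doteq c_{xs}^*c_{xs}$, this gives the usual form of the Hubbard model:
\[
H_\lambda=-\sum_{\langle x,y\rangle,\,s}(c_{xs}^*c_{ys}+c_{ys}^*c_{xs})+\lambda\sum_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12)\ .
\]

\begin{remark}[Scope]\label{scope}\mbox{}\newline
The results concern the von Neumann entropy at weak coupling. R\'enyi entropies are not treated. Neither are Ising chains without self-duality, whose critical field must be tuned. Luttinger liquids, for which $c=1$, are also not covered: their interaction is marginal, so (\ref{spec}) is not expected to hold.
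\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AR} A. Abdesselam, V. Rivasseau, Explicit fermionic tree expansions, Lett. Math. Phys. 44 (1998).
\bibitem{ABPM} N. J. B. Aza, J.-B. Bru, W. de Siqueira Pedra, L. C. P. A. M. M\"ussnich, Large deviations in weakly interacting fermions -- Generating functions as Gaussian Berezin integrals and bounds on large Pfaffians, arXiv preprint (May 2021).
\bibitem{BC} F. Brand\~ao, M. Cramer, Entanglement area law from specific heat capacity, Phys. Rev. B 92 (2015).
\bibitem{Motzkin} S. Bravyi, L. Caha, R. Movassagh, D. Nagaj, P. Shor, Criticality without frustration for quantum spin-1 chains, Phys. Rev. Lett. 109 (2012).
\bibitem{BP} J.-B. Bru, W. de Siqueira Pedra, Universal bounds for large determinants from non-commutative H\"older inequalities in fermionic constructive quantum field theory, Math. Models Methods Appl. Sci. 27 (2017).
\bibitem{BK} D. Brydges, T. Kennedy, Mayer expansions and the Hamilton--Jacobi equation, J. Stat. Phys. 48 (1987).
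\bibitem{CC} P. Calabrese, J. Cardy, Entanglement entropy and quantum field theory, J. Stat. Mech. (2004) P06002.
\bibitem{CC10} J. Cardy, P. Calabrese, Unusual corrections to scaling in entanglement entropy, J. Stat. Mech. (2010) P04023.
\bibitem{CV} E. Carlen, A. Vershynina, Recovery map stability for the data processing inequality, J. Phys. A 53 (2020).
\bibitem{ECP} J. Eisert, M. Cramer, M. Plenio, Area laws for the entanglement entropy, Rev. Mod. Phys. 82 (2010).
\bibitem{GM10} A. Giuliani, V. Mastropietro, The two-dimensional Hubbard model on the honeycomb lattice, Commun. Math. Phys. 293 (2010).
\bibitem{GM13} A. Giuliani, V. Mastropietro, Universal finite size corrections and the central charge in non-solvable Ising models, Commun. Math. Phys. 324 (2013).
\bibitem{GMR} A. Giuliani, V. Mastropietro, S. Rychkov, Gentle introduction to rigorous renormalization group: a worked fermionic example, JHEP 01 (2021) 026.
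\bibitem{H} M. Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech. (2007) P08024.
\bibitem{HW} M. Hastings, X.-G. Wen, Quasiadiabatic continuation of quantum states, Phys. Rev. B 72 (2005).
\bibitem{HLW} C. Holzhey, F. Larsen, F. Wilczek, Geometric and renormalized entropy in conformal field theory, Nucl. Phys. B 424 (1994).
\bibitem{JK} B.-Q. Jin, V. Korepin, Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture, J. Stat. Phys. 116 (2004).
\bibitem{KM} J. Keating, F. Mezzadri, Random matrix theory and entanglement in quantum spin chains, Commun. Math. Phys. 252 (2004).
\bibitem{LSS} H. Leschke, A. Sobolev, W. Spitzer, Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof, Phys. Rev. Lett. 112 (2014).
\bibitem{LR} E. Lieb, M. B. Ruskai, Proof of the strong subadditivity of quantum-mechanical entropy, J. Math. Phys. 14 (1973).
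\bibitem{Ma} L. Masanes, Area law for the entropy of low-energy states, Phys. Rev. A 80 (2009).
\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, Contemp. Math. 717 (2018).
\bibitem{OF} E. O'Brien, P. Fendley, Lattice supersymmetry and order-disorder coexistence in the tricritical Ising model, Phys. Rev. Lett. 120 (2018).
\bibitem{OAI} OpenAI, Polynomial PEPS approximation of gapped square-grid ground states, preprint (2026), github.com/openai/math.
\bibitem{Petz} D. Petz, Monotonicity of quantum relative entropy revisited, Rev. Math. Phys. 15 (2003).
\bibitem{RZFA} A. Rahmani, X. Zhu, M. Franz, I. Affleck, Phase diagram of the interacting Majorana chain model, Phys. Rev. B 92 (2015).
\bibitem{SW} M. Salmhofer, C. Wieczerkowski, Positivity and convergence in fermionic quantum field theory, J. Stat. Phys. 99 (2000).
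\bibitem{PS} W. de Siqueira Pedra, M. Salmhofer, Determinant bounds and the Matsubara UV problem of many-fermion systems, Commun. Math. Phys. 282 (2008).
\bibitem{SMX} B. Swingle, J. McGreevy, S. Xu, Renormalization group circuits for gapless states, Phys. Rev. B 93 (2016).
\bibitem{VMV} K. Van Acoleyen, M. Mari\"en, F. Verstraete, Entanglement rates and area laws, Phys. Rev. Lett. 111 (2013).
\bibitem{VLRK} G. Vidal, J. Latorre, E. Rico, A. Kitaev, Entanglement in quantum critical phenomena, Phys. Rev. Lett. 90 (2003).
\end{thebibliography}

\end{document}
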